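\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\g{\mathfrak g}
\def\m{\mathfrak m}
\def\uu{\mathfrak u}
\def\1{\mathbf 1}
\def\la{\lambda}
\def\pa{\partial}
\def\gr{\operatorname{gr}}
\def\re{\operatorname{Re}}
\def\hot{\mathbin{\widehat\otimes}}
\def\pf{\noindent{\bf Proof:}\ }
\def\qed{\hfill$\square$\medskip}

\begin{document}
\begin{center}
{\Large\bf Free Fields, Symplectic Leaves, and $C_2$-Cofiniteness}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that a quasi-lisse vertex operator algebra, completed at a general point of its associated variety, is the tensor product of a $\beta\gamma$ system and a $C_2$-cofinite vertex algebra which depends only on the symplectic leaf. This gives the free field realization proposed by Beem, Meneghelli and Rastelli, with power series in place of polynomials. In the same form we obtain inverse Hamiltonian reduction for every simple Lie algebra and every comparable pair of nilpotent orbits.
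\end{abstract}

\section{Introduction}

Quasi-lisse vertex operator algebras are expected to be built from free fields and $C_2$-cofinite algebras. Recall that $R_V=V/C_2(V)$ is a Poisson algebra, and that $V$ is quasi-lisse if the corresponding variety $X_V$ has finitely many symplectic leaves \cite{AK}. The $C_2$-cofinite algebras are those for which $X_V$ is a point. Beem, Meneghelli and Rastelli \cite{BMR} proposed that the vertex operator algebra of a four-dimensional superconformal theory is realized by $\dim X_V$ free bosonic fields together with a $C_2$-cofinite algebra. In their work the second factor is supplied by physics. The algebraic problem is to construct this factor, and the realization, from an arbitrary quasi-lisse $V$.

The evidence consists of families of examples. Realizations are given in \cite{Ad} for $\mathfrak{sl}_2$, in \cite{BMR} for the Deligne series, in \cite{BMPR} for rank two instanton theories, and in \cite{AKM} for algebras attached to Hilbert schemes. Recent related constructions concern hypertoric and quiver varieties \cite{AFM}, \cite{CSYZ}. All of these start from an explicit description of the algebra. We know of no earlier result that applies to every quasi-lisse algebra.

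A companion conjecture, known as inverse Hamiltonian reduction, predicts that the $W$-algebra $W^k(\g,f)$ embeds in the tensor product of $W^k(\g,f')$ with free fields whenever $f$ lies in the closure of the orbit of $f'$. Following work such as \cite{Ad} and \cite{Fe}, this was established in type $A$ in \cite{BN}. In other types we know it only for particular pairs.

We prove both statements in general, provided that the fields may be power series in the free fields. At a general point $y$ of $X_V$, the completion $\widehat V_y$ is the completed tensor product of a $\beta\gamma$ system and a $C_2$-cofinite vertex algebra $U$ (Theorem \ref{main}). The algebra $U$ is an ordinary, uncompleted vertex algebra, and it depends only on the leaf through $y$. A similar result holds at singular points with a conical slice, and for $W$-algebras it gives inverse reduction in all types and at all levels (Theorem \ref{walg}). One consequence makes no reference to completions: at a noncritical level, $W^k(\g,f)$ is simple exactly when the associated variety of its simple quotient is the whole Slodowy slice.

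These results fall short of the strongest form of the conjectures in two ways. First, we do not show that the series can be made finite; Remark \ref{rational} explains one obstacle. Second, $U$ is in general only graded by complex generalized eigenvalues. We produce a conformal vector in $U$, and a conformal realization, under a positivity condition (Proposition \ref{conf}).

The main idea comes from Abe, Buhl and Dong \cite{ABD}. They find a lowest weight vector in a weak module by using the spanning sets of \cite{GN} and \cite{Bu}: a mode can be repeated only a bounded number of times, so the weight can be lowered only a bounded amount. We apply this argument to the commutant of the free fields in $\widehat V_y$. A priori this commutant has poles of infinite order and weights of either sign. Its generators are nilpotent modulo $C_2$, so the weights are bounded below and the poles have finite order. The splitting itself is modelled on the theorems of Weinstein \cite{We} for Poisson manifolds, Losev \cite{Lo} for enveloping algebras, and Goddard and Schwimmer \cite{GS} for fields of weight $\frac12$. Completed localizations of vertex algebras appear earlier in \cite{AKMa}.

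Section 2 introduces the completions. Section 3 contains the spanning set and the bound on weights. The main theorem is proved in Section 4, and Section 5 treats conformal vectors and $W$-algebras. Basic properties of vertex algebras are used without comment.

\section{Completions of vertex algebras}

We work over $\C$. We write $Y(a,z)=\sum a_nz^{-n-1}$ and $\pa a=a_{-2}\1$, and use the identities
\begin{align}
[a_m,b_n]&=\sum_{i\ge0}\binom mi(a_ib)_{m+n-i},\label{comm}\\
(a_mb)_n&=\sum_{i\ge0}(-1)^i\binom mi\bigl(a_{m-i}b_{n+i}-(-1)^mb_{m+n-i}a_i\bigr),\label{iter}\\
a_nb&=\sum_{i\ge0}\frac{(-1)^{n+i+1}}{i!}\,\pa^i(b_{n+i}a).\label{skew}
\end{align}
The space $C_2(V)$ is spanned by the vectors $a_{-2}b$. The product and bracket of $R_V=V/C_2(V)$ are induced by $a_{-1}b$ and $a_0b$. We always assume that $R_V$ is finitely generated, and $X_V$ denotes its reduced spectrum.

Fix $y\in X_V$. Let $\m\subset R_V$ be its maximal ideal and $M\subset V$ the preimage of $\m$. A \emph{letter} is an operator $a_{-n-1}$ with $a\in M$ and $n\in\Z$, and its \emph{order} is $n+\frac12$. A \emph{word} is a product of letters applied to $\1$, and its order is the sum of their orders. For $s\in\frac12\Z$, let $J^s$ be the span of the words of order at least $s$.

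\begin{lem}\label{filt}
The space $J^s$ is spanned by words of order at least $s$ in which every $n$ is nonnegative. We have $J^0=V$ and $J^{1/2}=M$, and for $s\ge0$ the image of $J^s$ in $R_V$ is $\m^{2s}$. If $a\in J^s$ and $b\in J^t$, then $a_nb\in J^{s+t-n-1}$.
\end{lem}

\pf By \eqref{comm}, $[a_{-m-1},b_{-n-1}]$ is a combination of letters of order at least $m+n+\frac32$ and of the identity, and the identity occurs only if $m+n+1\le0$. So a commutator shortens a word without lowering its order. A letter with $n<0$ kills $\1$. Moving such letters to the right proves the first assertion by induction on length, and the second follows. The last follows from \eqref{iter} by induction on the length of the word $a$. \qed

Thus $\gr V=\bigoplus_{s\ge0}J^s/J^{s+1/2}$ is a graded vertex algebra. It is strongly generated by $\gr^{1/2}V=\m/\m^2$, so its graded pieces are finite dimensional. For $a,b\in\m/\m^2$ we have $a_nb=0$ if $n>0$, and
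$$a_0b=(a,b)\1,\qquad (a,b)=\{a,b\}(y).$$
We write $K$ for the radical of this form. Its rank is the dimension of the leaf through $y$.

\begin{de}
The completion of $V$ at $y$ is $\widehat V_y=\varprojlim V/J^s$. A complete algebra is a closed subalgebra $B$ of some $\widehat V_y$ such that $\gr B$ is strongly generated in degree $\frac12$.
\end{de}

We keep the notation $J^s$ for the induced filtrations. All products extend continuously to $\widehat V_y$. Identities \eqref{comm}--\eqref{skew} and the Jacobi identity remain valid as convergent sums, because their $i$-th terms take values in $J^{i-C}$ with $C$ depending only on the mode indices. However, $a_nb$ need not vanish for large $n$.

\begin{lem}\label{free}
Suppose $V$ is graded and freely generated by finitely many vectors $x^i$ of positive weight. Then $V\to\widehat V_y$ is injective and $\gr V$ is freely generated by $\m/\m^2$.
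\end{lem}

\pf The ordered monomials in the negative modes of the vectors $x^i-x^i(y)\1$ form a basis of $V$. It suffices to show that those of order at least $s$ span $J^s$. Take a word, expand its letters by \eqref{iter}, and reorder by \eqref{comm}. The order never decreases, the top weight never increases, and each commutator raises $\sum n$ by at least one. For a word in negative modes $\sum n$ is at most the top weight, so the process ends. \qed

\begin{de}
A grading operator is an operator $D$, continuous in the case of a complete algebra, such that $[D,a_n]=(Da)_n-(n+1)a_n$ and $D\1=0$. A vertex algebra $U$ with such an operator is grading restricted if it is the direct sum of the generalized eigenspaces $U_\la$ of $D$, and $\bigoplus_{\re\la\le r}U_\la$ is finite dimensional for every real $r$.
\end{de}

If $\theta$ is a vector with $\theta_0=\pa$, then $\theta_1$ is a grading operator by \eqref{comm}.

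Now let $V$ be a vertex operator algebra of CFT type, with conformal vector $\omega$. We allow half-integer weights. Let $E$ be the derivation of $R_V$ induced by $L(0)$.

\begin{de}
The point $y$ is general if $X_V$ is smooth at $y$ with nondegenerate Poisson structure. It is conical if, for some $h\in R_V$, the derivation $\Delta=E-\{h,\cdot\}$ preserves $\m$, and its eigenvalues on $K$ modulo the classes of nilpotent elements have positive real part. It is strictly conical if this holds for all eigenvalues on $K$.
\end{de}

This makes sense because derivations preserve the nilradical, and because $(\Delta a,b)+(a,\Delta b)=(a,b)$, so that $\Delta$ preserves $K$.

A general point is conical. Indeed, Hamiltonian vector fields span the tangent space there, and $K$ consists of the classes of nilpotent elements. If $V$ is quasi-lisse, the general points are dense in $X_V$. For a quotient of a noncritical affine algebra $V^k(\g)$, every nilpotent point $f$ is strictly conical. In that case $K$ is a quotient of the centralizer $\g^f$, and we take for $h$ half the semisimple element of an $\mathfrak{sl}_2$-triple.

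\section{A spanning set with bounded repetitions}

In this section $B$ is a complete algebra. Let $F^k$ be the closed span of the words $a^1_{-n_1-1}\cdots a^r_{-n_r-1}\1$ in $B$ with $n_i\ge0$ and $\sum n_i\ge k$. Then $F^k\subset J^k$, and $F^1$ is the closure of $C_2(B)$.

Li \cite{Li} proved that for a vertex algebra the space $\bigoplus F^k/F^{k+1}$ is a commutative associative algebra under $a_{-1}b$, with derivation $\pa$. The proof applies to $B$ with closed spans: each commutator raises $\sum n_i$ by at least one, which gives commutativity and removes the terms of \eqref{iter} containing a nonnegative mode. The algebra $A=B/F^1$ is a quotient of a power series ring. Its maximal ideal $\m_A$ satisfies $\m_A/\m_A^2=\gr^{1/2}B$.

\begin{lem}\label{span}
Let $z^1,\dots,z^m\in J^{1/2}$ represent a basis of $\gr^{1/2}B$. There are integers $Q_0,Q_1,\dots$ such that each $F^k$ is the closed span of the words
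$$z^{i_1}_{-n_1-1}\cdots z^{i_r}_{-n_r-1}\1,\qquad n_1\ge\dots\ge n_r\ge0,\quad \sum n_j\ge k,$$
in which a letter $z^i_{-n-1}$ with $z^i$ nilpotent in $A$ occurs fewer than $Q_n$ times.
\end{lem}

\pf The $z^i$ generate $A$ topologically. Hence the monomials in the $\pa^nz^i$ with $k$ derivatives in all span a dense subspace of $F^k/F^{k+1}$. In characteristic zero a derivation preserves the nilradical. So there is $Q_n$ with $(\pa^nz^i)^{Q_n}=0$ for all nilpotent $z^i$, and monomials with more repetitions vanish. The closed span of the listed words therefore agrees with $F^k$ modulo $J^l$ for every $l$. \qed

\begin{prop}\label{bound}
Let $D$ be a grading operator of $B$ which preserves $J^{1/2}$. Suppose its eigenvalues on $\m_A/\m_A^2$, modulo the classes of nilpotent elements of $A$, have positive real part. Then:

1) $B=\prod_\la U_\la$, where $U=\bigoplus_\la U_\la$ is a grading restricted, finitely strongly generated vertex algebra whose completion is $B$.

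2) $A=\prod_\la(R_U)_\la$. In particular $U$ is $C_2$-cofinite if $\dim A<\infty$.

3) Every proper graded ideal of $U$ lies in $J^{1/2}$.
\end{prop}

\pf The operator $D$ preserves each $J^s$. Let $U_\la$ be the inverse limit of its generalized $\la$-eigenspaces on the finite dimensional spaces $B/J^s$. Then $B=\prod U_\la$, and every closed $D$-stable subspace is the product of its components. For $a\in U_\la$ and $b\in U_\mu$ we have $a_nb\in U_{\la+\mu-n-1}$.

The nilradical of $A$ is closed and $D$-stable. So we can choose the $z^i$ of Lemma \ref{span} homogeneous, of weights $\la_i$, with each $z^i$ either nilpotent in $A$ or satisfying $\re\la_i\ge\epsilon>0$. Choose $\Lambda\ge1$ with $\re\la_i\ge-\Lambda$ for all $i$.

Consider a word from Lemma \ref{span} with $\sum n_j=k$ and with $p$ letters that are not nilpotent. Among its nilpotent letters, at most $k/(2\Lambda)$ have $n\ge2\Lambda$. By the bound on repetitions, at most $C$ have $n<2\Lambda$, where $C$ is a constant. Its weight $\la$ therefore satisfies
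\begin{equation}\label{wt}
\re\la\ \ge\ k+\epsilon p-\Lambda\Bigl(\frac{k}{2\Lambda}+C\Bigr)=\frac k2+\epsilon p-\Lambda C.
\end{equation}
An upper bound on $\re\la$ thus bounds $k$, $p$ and the length of the word. Finite dimensional subspaces are closed, so $U$ is spanned by these words and is grading restricted. In particular $a_nb=0$ for $a,b\in U$ and large $n$, and $U$ is a vertex algebra.

The subspaces $J^s$ and $C_2(U)$ defined within $U$ are graded, and they are dense in $J^s\subset B$ and in $F^1$. This finishes 1) and 2).

If a graded ideal $I$ is not contained in $J^{1/2}$, it contains a vector of weight $0$ outside $J^{1/2}$. This vector is a unit in the finite dimensional local algebra $(R_U)_0$. Hence $\1\in I+F^1$, and taking powers gives $\1\in I+F^k$ for all $k$. By \eqref{wt}, $F^k$ has no component of weight $0$ for large $k$. So $\1\in I$. \qed

\section{The splitting theorem}

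We first construct free fields in $\widehat V_y$ and then apply Proposition \ref{bound} to their commutant.

For a space $\uu$ with a symplectic form, let $S(\uu)$ be the vertex algebra freely generated by $\uu$ in weight $\frac12$, with $u_nu'=\delta_{n,0}(u,u')\1$ for $n\ge0$. This is the $\beta\gamma$ system $S_d$, where $\dim\uu=2d$. We write $S(\uu)\hot B$ for the completed tensor product. For $U$ as in Proposition \ref{bound} we set $S_d\hot U=S_d\hot B$. This is the product of the weight spaces of $S_d\otimes U$.

Put $a_\la b=\sum_{n\ge0}\la^na_nb/n!$, where $\la$ is now a formal variable. Then \eqref{skew} reads $a_\la b=-b_{-\la-\pa}a$, with the powers of $\pa$ applied last. The next lemma is the well-known exactness of the variational complex (cf.\ \cite{DK2}).

\begin{lem}\label{var}
Let $G=\gr V$, and let $u^i,x_i\in\gr^{1/2}V$ be finite families with $(u^i,x_j)=\delta_{ij}$. Let $Z$ be the common kernel of the $u^i_n$ with $n\ge0$.

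1) If $a_0u^i=0$ for all $i$, then $a\in Z+\pa G$.

2) If $u^i_\la f^j+f^i_\la u^j=0$ for all $i,j$, then $f^i=a_0u^i$ for some $a\in G$.

3) Suppose $c^{ij}(\la)\in G[\la]$ satisfy $c^{ij}(\la)=-c^{ji}(-\la-\pa)$ and
$$u^i_\la c^{jk}(\mu)-u^j_\mu c^{ik}(\la)+u^k_{-\la-\mu-\pa}c^{ij}(\la)=0.$$
Then $c^{ij}(\la)=u^i_\la f^j+f^i_\la u^j$ for some $f^i\in G$.

Homogeneous data have homogeneous solutions.
\end{lem}

\pf The operators $x_i^{(n)}=n!\,(x_i)_{-n-1}$, $n\ge0$, commute. Together with the $u^i_n$ they span a Heisenberg algebra, so $G=\C[x_i^{(n)}]\otimes Z$. The operator $u^i_\la$ is $\sum_n\la^n\,\pa/\pa x_i^{(n)}$.

Consider the polynomial de Rham complex in these variables with coefficients in $Z$. Encode a $p$-form as an alternating family $\eta^{i_1\dots i_p}\in G[\la_1,\dots,\la_p]$, with $\la^n$ marking $dx_i^{(n)}$. Its differential is
$$(\delta\eta)^{i_0\dots i_p}=\sum_l(-1)^l\,u^{i_l}_{\la_l}\,\eta^{i_0\dots\widehat{i_l}\dots i_p}.$$
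Translation acts on forms by $\pa+\sum\la_l$. It commutes with $\delta$ and with the contraction $\iota$ by the Euler field of the variables $x_i^{(n)}$. On $p$-forms of polynomial degree $N$ we have $\delta\iota+\iota\delta=N+p$. So the quotient of the complex by the image of translation is exact wherever $N+p>0$. Eliminating the last variable $\la_l$ in this quotient gives the three assertions, for $p=0,1,2$. \qed

\begin{de}
A frame is a finite dimensional subspace $\uu\subset J^{1/2}\subset\widehat V_y$ such that $u_\la u'=(u,u')\1$ for $u,u'\in\uu$, with the form nondegenerate. It is maximal if its image in $\m/\m^2$ is a complement to $K$.
\end{de}

\begin{lem}\label{darboux}
Every nondegenerate subspace $\bar\uu$ of $\m/\m^2$ is the image of a frame.
\end{lem}

\pf Lift a basis of $\bar\uu$ to vectors $u^i\in J^{1/2}$. Suppose that
$$u^i_nu^j-\delta_{n,0}(u^i,u^j)\1\in J^{r-n}\qquad(n\ge0).$$
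This is true for $r=\frac12$. Let $c^{ij}_n\in\gr^{r-n}V$ be the class of the left side, which is zero for $n>r$, and put $c^{ij}(\la)=\sum\la^nc^{ij}_n/n!$.

Apply \eqref{skew} to $u^i,u^j$, and apply \eqref{comm} with $m,n\ge0$ to $u^k$. The constant terms drop out, and the leading terms are the two hypotheses of Lemma \ref{var} 3). Lift the resulting solution to vectors $f^i\in J^{r+1/2}$. Since $f^i_nf^j\in J^{2r-n}$, the vectors $u^i-f^i$ satisfy the displayed condition with $r+\frac12$ in place of $r$. The successive corrections converge to a basis of a frame. \qed

\begin{lem}\label{split}
Let $\uu$ be a frame and let
$$B=\{v\in\widehat V_y\mid u_nv=0\text{ for }u\in\uu,\ n\ge0\}.$$
Then $B$ is a complete algebra with $\gr^{1/2}B=\bar\uu^\perp$, and $\widehat V_y\cong S(\uu)\hot B$. The projection $P:\widehat V_y\to B$ which kills the terms of positive weight in $S(\uu)$ commutes with $\pa$, and $P(v_nb)=(Pv)_nb$ for $b\in B$.
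\end{lem}

\pf By \eqref{comm}, the modes of $\uu$ satisfy the Heisenberg relations and commute with the modes of $B$. So $B$ is a closed subalgebra, and by \eqref{iter} the map $s\otimes b\mapsto s_{-1}b$ is a homomorphism $S(\uu)\otimes B\to\widehat V_y$.

Write the negative modes of $\uu$ as variables $x$ and the nonnegative modes as the derivatives $\pa_x$. The sum
$$P=\sum_\alpha\frac{(-x)^\alpha}{\alpha!}\,\pa_x^\alpha$$
converges, since only finitely many monomials $x^\alpha$ have order below a given bound. It preserves the filtration and is a projection onto $B$. The same formula projects $\gr V$ onto the commutant $Z$ of $\bar\uu$, which is strongly generated by $\bar\uu^\perp$. Hence $\gr B=Z$. As $\gr V=S(\bar\uu)\otimes Z$, our homomorphism becomes an isomorphism after completion.

The image and the kernel of $P$ are stable under $\pa$ and under the modes of $B$. The last formula now follows from \eqref{skew}. \qed

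\begin{lem}\label{conj}
Any two maximal frames are conjugate under a filtered automorphism of $\widehat V_y$.
\end{lem}

\pf Choose bases $u^i$ and $v^i$ with the same image in $(\m/\m^2)/K$. Suppose $f^i=v^i-u^i\in J^r$.

If $r=\frac12$, the classes of the $f^i$ lie in $K$. Put $a=-\sum(x_i)_{-1}f^i$, where $x_i$ is the basis dual to $u^i$. On $\m/\m^2$ the derivation $a_0$ sends $u^i$ to $f^i$ and kills $K$. It is therefore nilpotent on each $\widehat V_y/J^s$.

If $r\ge1$, the equality $v^i_\la v^j=u^i_\la u^j$ gives $u^i_\la f^j+f^i_\la u^j=0$ in $\gr V$. By Lemma \ref{var} 2) there is $a\in J^{r+1/2}$ with $a_0u^i\equiv f^i$ modulo $J^{r+1/2}$. Here $a_0$ raises the filtration by $r-\frac12$.

In both cases $\exp(a_0)$ is an automorphism taking $u^i$ to $v^i$ modulo $J^{r+1/2}$. The product of these automorphisms converges. \qed

We call the commutant of a maximal frame the \emph{transversal algebra} of $V$ at $y$. It is well defined up to isomorphism. Our main theorem says that it is the completion of an ordinary vertex algebra.

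\begin{thm}\label{main}
Let $V$ be a vertex operator algebra of CFT type with $R_V$ finitely generated. Let $y$ be a conical point on a leaf of dimension $2d$.

1) There is a grading restricted, finitely strongly generated vertex algebra $U$ such that
$$\widehat V_y\cong S_d\hot U.$$
It contains a vector $\omega_U\in U_2$ with $(\omega_U)_0=\pa$ and $(\omega_U)_1=D$.

2) If $y$ is general, then $U$ is $C_2$-cofinite, and the completion of $R_V$ at $y$ is $R_U[[u^1,\dots,u^{2d}]]$.

3) $U$ has a unique simple quotient $\bar U$. If $V$ is simple, then $V$ embeds in $S_d\hot\bar U$ with dense image.

In particular, every simple quasi-lisse $V$ has such an embedding with $2d=\dim X_V$ and with $\bar U$ simple and $C_2$-cofinite.
\end{thm}

\pf Choose a maximal frame, and let $B$ and $P$ be as in Lemma \ref{split}. Lift the element $h$ in the definition of a conical point to $V$, and put
$$\theta=P(\omega+\pa h).$$
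For $b\in B$, Lemma \ref{split} gives
$$\theta_0b=\pa b,\qquad \theta_1b=P\bigl((L(0)-h_0)b\bigr).$$
So $D=\theta_1$ is a grading operator of $B$. It preserves $J^{1/2}$, and it acts on $\gr^{1/2}B=K$ as $\Delta$.

Divide both sides of $\widehat V_y\cong S_d\hot B$ by the closure of $C_2$. By Lemma \ref{filt}, this identifies the completion of $R_V$ at $y$ with $A[[u^1,\dots,u^{2d}]]$. Setting the $u^i$ equal to zero is a ring homomorphism to $A$ which induces the identity on $K$. So the class in $K$ of a nilpotent element of $R_V$ is the class of a nilpotent element of $A$. Proposition \ref{bound} now applies and gives $U$.

Let $\omega_U$ be the component of $\theta$ of weight $2$. The operators $\theta_0$ and $\theta_1$ are homogeneous of degrees $1$ and $0$, so they equal the corresponding modes of $\omega_U$. This proves 1).

If $y$ is general, then $\m_A$ is generated by nilpotent elements. So $A$ is finite dimensional, and 2) follows.

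Every ideal of $U$ is stable under $(\omega_U)_1$ and hence graded. By Proposition \ref{bound} 3), the sum of the proper ideals is proper, and this gives $\bar U$. The map $V\to S_d\hot\bar U$ has dense image, and its kernel is an ideal not containing $\1$. This proves 3). \qed

The series obtained in this way define operators on Fock space. Indeed, by Lemma \ref{filt}, only finitely many terms of a given mode act nontrivially on a given vector of the graded dual of $S_d\otimes U$.

\begin{prop}
Up to isomorphism, the vertex algebra $U$ depends only on $V$ and on the leaf through $y$.
\end{prop}

\pf We first show that $B$ determines $U$. Consider the group of pairs $(g,c)$, where $c\in\C^*$ and $g$ is a filtered linear automorphism of $B$ with $g(a_nb)=c^{-n-1}(ga)_n(gb)$. It is an extension of a closed subgroup of $GL(K)\times\C^*$ by a pro-unipotent group, so its maximal tori are conjugate.

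The weights of $U$, together with $1$, generate a finitely generated subgroup of $\C$, so the grading defines a torus in this group. A maximal torus containing it preserves the finite dimensional spaces $U_\la$. Hence $U$ is the span of the eigenvectors of a maximal torus. Any two choices of $U$ are thus related by a pair $(g,c)$. Composing with an element of the grading torus makes $c=1$.

By Lemma \ref{conj}, it remains to show that $\widehat V_y$ is constant along a leaf. Let $y(t)$ be an integral curve of $\{f,\cdot\}$, defined on a disc with structure sheaf $\mathcal O$. Define $\mathcal J^s\subset V\otimes\mathcal O$ as before, using the kernel of evaluation at $y(t)$ in place of $M$. The quotient $(V\otimes\mathcal O)/\mathcal J^s$ is pulled back from the analogous coherent sheaf on $X_V$, and its fibres are the spaces $V/J^s$ at the points $y(t)$.

The operator $d/dt+f_0$ is a derivation of all products and preserves the kernel of evaluation. It therefore gives a connection on each of these coherent sheaves, which are thus vector bundles. Parallel transport is compatible with the products and identifies the algebras $\widehat V_{y(t)}$. Any two points of a leaf are joined by a chain of such curves. \qed

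\section{Conformal vectors and $W$-algebras}

We now put the conformal vector in a standard form, and then compute $U$ for $W$-algebras.

Choose generators $\beta^i,\gamma^i$ of $S_d$ with $(\beta^i,\gamma^j)=\delta_{ij}$ and all other pairings zero, and write $\beta=\beta^1$, $\gamma=\gamma^1$. The usual conformal vector
$$\omega_S=\tfrac12\sum_i\bigl((\pa\gamma^i)_{-1}\beta^i-(\pa\beta^i)_{-1}\gamma^i\bigr)$$
has central charge $-d$.

\begin{prop}\label{conf}
Suppose $y$ is strictly conical and is not the vertex of $X_V$. Then $\omega_U$ satisfies the Virasoro relations, with some central charge $c_U$. The isomorphism of Theorem \ref{main} can be chosen so that
\begin{equation}\label{normal}
\omega=\omega_U+\omega_S-\tfrac12\pa\beta+\kappa\,\pa^2\log(1+\gamma),\qquad \kappa=\frac{c_V-c_U+d}{12}.
\end{equation}
\end{prop}

\pf Apart from $\C\1$, all weights in $U$ have positive real part. So $(\omega_U)_n\omega_U$ is zero for $n\ge4$ and a scalar for $n=3$. Then \eqref{skew} gives $(\omega_U)_2\omega_U=0$ and $\pa(D\omega_U-2\omega_U)=0$. A vector killed by $\pa$ is central, so it is killed by $D$ and has weight $0$. Hence $D\omega_U=2\omega_U$, and the Virasoro relations hold.

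A component $\theta'$ of $\theta$ of weight different from $2$ has $\theta'_1=0$. Applying \eqref{skew} to $\theta'_1\omega_U$ gives $D\theta'\in\pa U$, so $\theta'\in\pa U$ unless its weight is $0$. The component of weight $0$ is $\omega(y)\1$. It vanishes because $\Delta\omega=2\omega$ in $R_V$ and $\Delta R_V\subset\m$. Therefore $v=\omega-\omega_S-\omega_U$ satisfies $Pv\in\pa B$. Also $v_0$ kills the frame. Applying Lemma \ref{var} 1) to the successive leading terms of $v-Pv$, we get $v=\pa q$ with $q\in J^{1/2}$.

Now $L(0)=(\omega_S+\omega_U)_1-q_0$, and $E$ does not vanish at $y$. So the class of $q$ is not in $K$. Choose the basis of the frame so that this class lies in $-\frac12\beta+K$.

Let $\omega'$ be the right side of \eqref{normal}. The vector $\omega_S-\frac12\pa\beta$ is the image of $\omega_S$ under the automorphism $\gamma\mapsto1+\gamma$ of $S_d$. Its $\la$-bracket with $\varphi=\log(1+\gamma)$ is $\pa\varphi+\la/2$, and $\varphi_\la\varphi=0$. It follows that $\omega'$ is a Virasoro vector of central charge $c_U-d+12\kappa=c_V$.

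Write $\omega'=\omega''-\frac12\pa\beta$. Then $\omega''_0=\pa$ and $\omega''_1$ preserves $J^{1/2}$. By \eqref{comm} and \eqref{skew},
\begin{equation}\label{est}
\omega''_nJ^s\subset J^{s+1-n}\quad(n\ge0),\qquad a_0\omega''\in\pa J^s\quad(a\in J^s).
\end{equation}

Suppose $\omega=\omega'+\pa p$ with $p\in J^r$. We seek $a\in J^{r+1/2}$ with $a_0\beta\equiv p$ modulo $J^{r+1/2}$. Initially $r=\frac12$ and the class of $p$ is in $K$. Then $a=-\gamma_{-1}p$ works, and as in Lemma \ref{conj} the operator $a_0$ kills $K$ and can be exponentiated.

For $r\ge1$, subtract the Virasoro relations for $\omega$ and $\omega'$:
$$\omega'_\la\pa p+(\pa p)_\la\omega'+(\pa p)_\la\pa p=(\pa+2\la)\pa p.$$
Give $\la$ order $1$. By \eqref{est}, all terms have order at least $r+2$, except for $\frac12\la(\pa+\la)(\beta_\la p+p_\la\beta)$, which has order at least $r+\frac32$. Hence $\beta_\la p+p_\la\beta=0$ in $\gr V$. Lemma \ref{var} 2), applied to the single field $\beta$, gives $a$.

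In either case \eqref{est} shows that $\exp(2a_0)\omega\in\omega'+\pa J^{r+1/2}$. The product of these automorphisms converges and takes $\omega$ to $\omega'$. \qed

Next let $\g$ be a simple Lie algebra, identified with its dual, and let $f$ be nilpotent, with orbit $O_f$ and Slodowy slice $\mathcal S_f$. Let $\mathfrak n$ be the positive part of the Dynkin grading, and $N$ its group. We use the following facts from \cite{KW}, \cite{DK1}, \cite{GG} and \cite{Ar}.

The algebra $W=W^k(\g,f)$ is the zeroth cohomology of $C=V^k(\g)\otimes\Phi$ with respect to an odd derivation $Q$ with $Q^2=0$. Here $\Phi$ is generated by free fields, even ones indexed by $\g_{1/2}$ and odd ones indexed by $\mathfrak n\oplus\mathfrak n^*$. The complex $R_C$ is the classical BRST complex of a moment map $\mu:\g\times\g_{1/2}^*\to\mathfrak n^*$. This map is submersive along $\mu^{-1}(0)\cong N\times\mathcal S_f$. Finally, $W$ is freely generated in positive weights, and restriction of cocycles gives $R_W\cong\C[\mathcal S_f]$.

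Lemmas \ref{filt}, \ref{free} and \ref{var}--\ref{conj} use no conformal vector, and their proofs hold for superalgebras with the usual sign rule. So they apply to $C$.

\begin{lem}\label{brst}
For $y\in\mathcal S_f\subset\mu^{-1}(0)$, there is a frame $\uu$ with $\widehat C_y\cong S(\uu)\hot\widehat W_y$.
\end{lem}

\pf Since $\mu(y)=0$, the derivation $Q$ preserves the filtration. On $\gr^{1/2}C$ it gives a complex
$$\mathfrak n\longrightarrow T_y^*(\g\times\g_{1/2}^*)\longrightarrow\mathfrak n^*,$$
whose only cohomology is $T_y^*\mathcal S_f$, in the middle. Choose a subspace $L$ of the middle term mapping isomorphically to $\mathfrak n^*$, and put $\bar\uu=\mathfrak n\oplus Q\mathfrak n\oplus L\oplus\mathfrak n^*$. The form is $Q$-invariant, so $Q\mathfrak n$ is isotropic and is paired perfectly with $L$. Thus $\bar\uu$ is nondegenerate. It is also a free module over $\C[Q]/(Q^2)$.

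The construction of Lemma \ref{darboux} can be made compatible with $Q$. By freeness, every $Q$-equivariant map $\bar\uu\to\gr^sC$ lifts equivariantly to $J^s$. If the current lift of $\bar\uu$ is equivariant, then $c$ is $Q$-invariant. The contraction $\iota$ does not depend on the basis of $\bar\uu$, so the correction is again equivariant. We obtain a $Q$-stable frame $\uu$.

Its commutant $B$ is $Q$-stable and purely even, so $Q$ kills $B$. The complex $S(\uu)$ is acyclic in each positive weight. Hence $H(\widehat C_y,Q)=B$, and $C\to\widehat C_y$ induces a homomorphism $W\to B$. This map is filtered, and in degree $\frac12$ it is the identity of $T_y^*\mathcal S_f$. Both $\gr W$ and $\gr B$ are freely generated in that degree, by Lemma \ref{free}. So $\widehat W_y\cong B$. \qed

\begin{thm}\label{walg}
Let $k\in\C$, let $f,f'$ be nilpotent with $f\in\overline{O_{f'}}$, and put $2d=\dim O_{f'}-\dim O_f$. For $y\in\mathcal S_f\cap O_{f'}$, the completion of $W^k(\g,f)$ at $y$ is $S_d\hot W^k(\g,f')$. In particular there is an embedding with dense image
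$$W^k(\g,f)\hookrightarrow S_d\hot W^k(\g,f').$$
\end{thm}

\pf By Lemma \ref{brst}, the transversal algebra of $W^k(\g,f)$ at $y$ is the commutant of a maximal frame in $\widehat C_y$. The same is true of the transversal algebra of $V^k(\g)$ at $y$, since $\Phi$ is generated by free fields. By Lemma \ref{conj} the two are isomorphic.

The adjoint group acts on $V^k(\g)$, so in the second algebra we may replace $y$ by $f'$. Applying the previous paragraph to $f'\in\mathcal S_{f'}$, we get the transversal algebra of $W^k(\g,f')$ at $f'$. The Poisson structure of $\mathcal S_{f'}$ vanishes there, so this is the whole completion of $W^k(\g,f')$.

The leaf of $\mathcal S_f$ through $y$ has dimension $2d$, and injectivity follows from Lemma \ref{free}. \qed

\begin{rem}\label{rational}{\rm
One cannot in general replace these series by finite expressions inducing a birational map of associated varieties. Take $f=0$ and $f'$ principal. Such a map would be a birational Poisson isomorphism between $\g$ and the product of $\mathcal S_{f'}$ with a rational symplectic variety. Comparing the Poisson centres of the function fields, we would find that $\C(\g)$ is purely transcendental over its field of adjoint invariants. By \cite{CKPR} this is false when $\g$ is not of type $A$, $C$ or $G_2$.}
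\end{rem}

We end with the application mentioned in the introduction. For $f=0$ it is the main theorem of \cite{AJM}, which also treats the reduction of the simple affine algebra.

\begin{cor}
Let $k$ be noncritical and let $I$ be a nonzero ideal of $W=W^k(\g,f)$. Then $X_{W/I}\ne\mathcal S_f$. Hence $W$ is simple if and only if its simple quotient has associated variety $\mathcal S_f$.
\end{cor}

\pf The Wakimoto homomorphism \cite{Fr} maps $V^k(\g)$ to the tensor product of a $\beta\gamma$ system and a nondegenerate Heisenberg algebra. It induces a dominant, generically finite map of associated varieties. By Lemma \ref{free}, it is an isomorphism on completions wherever that map is \'etale. The conjugates of $\mathcal S_f$ are dense in $\g$, so we can choose $y\in\mathcal S_f$ conjugate to the image of such a point.

Then $\widehat C_y$ is a space of power series in creation operators, and all partial derivatives occur among the modes. So it has no closed ideals other than zero and itself. By Lemma \ref{brst} the same holds for $\widehat W_y$. The closure of $I$ is nonzero by Lemma \ref{free}, so it is all of $\widehat W_y$. Thus some element of $I$ does not vanish at $y$, and $y\notin X_{W/I}$. \qed

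\end{document}
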